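\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\C}{\mathcal C}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Esg}{\mathcal E_{\mathrm{sg}}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Sys}{Sys}
\DeclareMathOperator{\dist}{dist}
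\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[The singular set of minimizing $p$-harmonic maps]{Regularity of the singular set of minimizing $p$-harmonic maps when $1<p\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$p$-harmonic mapping, singular set, line defect, uniqueness of tangent maps, topological obstruction}
\subjclass[2020]{58E20 (35B65, 49N60)}

\begin{abstract}
We study the singular set of minimizing $p$-harmonic maps, $1<p\le2$, from a domain of $\R^n$ into an arbitrary compact real-analytic Riemannian manifold. We show that, outside a closed set of topological dimension at most $m-1$, it is a $C^{1,\alpha}$ submanifold of dimension $m=n-\lfloor p\rfloor-1$ along which tangent maps are unique. No integrability of Jacobi fields is required, and the classical case $p=2$ is included. For maps into the circle or a projective space with $p<2$, the exceptional set has Hausdorff dimension at most $n-3$. In dimension $3$ their defects are thus $C^{1,\alpha}$ curves away from isolated points.
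\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\Omega\subset\R^n$ be open, let $\N\subset\R^\nu$ be a compact connected Riemannian manifold without boundary and let $1<p\le2$. We call $u\in W^{1,p}_\loc(\Omega,\N)$ a \emph{minimizing $p$-harmonic map}, or a \emph{minimizer}, if on every ball $B\Subset\Omega$ it achieves
\[
 \inf\Bigl\{\int_B\frac{|Dv|^p}{p}: v\in W^{1,p}(B,\N),\ v=u\text{ on }\partial B\Bigr\}.
\]
The topology of $\N$ can force such maps to be discontinuous. When $\N$ is not simply connected, a boundary condition may even admit no extension of finite Dirichlet energy, although it admits extensions of finite $p$-energy for $p<2$ \cite{HL87}. Minimizers with $p<2$ then provide a model for topological defects, such as the disclinations of nematic liquid crystals.

On a planar domain these defects are isolated points. Their charges and positions as $p\nearrow2$ were determined by Robert \textsc{Hardt} and Fang-Hua \textsc{Lin} for the circle \cite{HL95}, and by Jean \textsc{Van Schaftingen} and Beno\^it \textsc{Van Vaerenbergh} for a general compact target \cite{VV}. In higher dimensions, under various assumptions on $\N$, the energy concentrates as $p\nearrow2$ on a stationary or mass-minimizing object of codimension two \cite{Stern,BVV,CLOO}. These results describe the limit. They leave open whether the defects of the minimizers themselves are curves or surfaces in the classical sense. For $p=2$ this question goes back to the regularity theory of Richard \textsc{Schoen} and Karen \textsc{Uhlenbeck} \cite{SU}.

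Let $\Sing u$ be the complement in $\Omega$ of the largest open set on which $u$ is continuous, and set
\[
 k\doteq\lfloor p\rfloor+1\in\{2,3\},\qquad m\doteq n-k .
\]
The Hausdorff dimension of $\Sing u$ is at most $m$ \cite{SU,HL87,Luckhaus}. We assume $m\ge1$ and we fix once and for all an arbitrary $\alpha\in(0,1)$. A \emph{tangent map} of $u$ at $a$ is a limit of $u(a+r_j\,\cdot)$ along some sequence $r_j\searrow0$.

\begin{definition}
A point $a\in\Sing u$ is a \emph{regular defect} if, in some neighborhood of $a$, the set $\Sing u$ is an embedded $C^{1,\alpha}$ submanifold of dimension $m$, and $u$ has at each point of this submanifold a unique tangent map, which is invariant under translations along the tangent plane. The set of regular defects is denoted by $\Gamma_u$.
\end{definition}

Our first result requires nothing from the minimizer, and only analyticity from the target.

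\begin{theorem}\label{thm:structure}
Let $1<p\le2$ and let $\N$ be a compact real-analytic Riemannian manifold. For every minimizing $p$-harmonic map $u:\Omega\to\N$, the relatively closed set $\Sing u\setminus\Gamma_u$ has topological dimension at most $m-1$.
\end{theorem}

For instance, the singular set of a minimizing harmonic map on a $4$-dimensional domain consists of disjoint $C^{1,\alpha}$ curves and of a closed totally disconnected set. The same holds on a $3$-dimensional domain when $p<2$.

Topology allows one to decide that a given point is a regular defect. We call \emph{cylinder} a nonconstant minimizer on $\R^n$ which, after a rotation, has the form $(x,y)\in\R^k\times\R^m\mapsto\varphi(x/|x|)$. Its \emph{link} $\varphi:\Sph^{k-1}\to\N$ is a closed geodesic if $p<2$ and a harmonic sphere if $p=2$. The \emph{top stratum} $\Top u$ is the set of points at which some tangent map is a cylinder. The \emph{density} of $u$ at $a$ is
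\[
 \Theta_u(a)\doteq\lim_{r\searrow0}\theta_u(a,r),\qquad\text{where }\theta_u(a,r)\doteq r^{p-n}\int_{B(a;r)}|Du|^p .
\]
At a point of $\Top u$ it is a fixed multiple of the $p$-energy of the link.

\begin{theorem}\label{thm:criterion}
Let $p$, $\N$ and $u$ be as in theorem \ref{thm:structure}. Assume that some tangent map of $u$ at $a$ is a cylinder whose link is not homotopic to a constant, and that
\begin{equation}\label{eq:lsc}
 \lim_{\rho\searrow0}\ \inf\{\Theta_u(b):b\in\Top u\cap B(a;\rho)\}=\Theta_u(a).
\end{equation}
Then $a\in\Gamma_u$.
\end{theorem}

For $p$ close to $2$ from below, the topological assumption is automatic. Following \cite{MRV,VV}, a free homotopy class of loops is \emph{atomic} when splitting it into several charges cannot decrease the sum of the squared lengths (see section \ref{sec:lines}). The \emph{systole} $\Sys(\N)$ is the least length of a non-contractible loop.

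\begin{theorem}\label{thm:lines}
Let $\N$ be a compact real-analytic Riemannian manifold. There exists $p_0=p_0(\N)<2$ such that the following holds for every minimizing $p$-harmonic map $u:\Omega\to\N$ with $1<p<2$.
\begin{enumerate}[(i)]
\item If $p>p_0$, then $\Gamma_u$ is dense in $\Top u$.
\item Assume either that $\N$ is the circle or a round real projective space, or that $p>p_0$ and all nontrivial atomic classes have length $\Sys(\N)$. Then $\Gamma_u=\Top u$. The set $\Sing u\setminus\Gamma_u$ has Hausdorff dimension at most $n-3$, and it is locally finite if $n=3$.
\end{enumerate}
\end{theorem}

The first alternative in (ii) covers uniaxial nematics ($\mathbb{RP}^2$) and Cosserat materials ($SO(3)\simeq\mathbb{RP}^3$) for all $p\in(1,2)$. The second covers biaxial nematics, whose target is the quotient of $\Sph^3$ by the quaternion group.

For general targets, the best description of the singular set of which we are aware is its rectifiability. It is due to Leon \textsc{Simon} for $p=2$ and analytic targets \cite{Simon95}, to Aaron \textsc{Naber} and Daniele \textsc{Valtorta} for $p=2$ and smooth targets \cite{NV}, and to Mattia \textsc{Vedovato} for general $p$ \cite{Vedovato}; see also \cite{NVV}. For harmonic maps into $\Sph^2$, the singular set was shown to be a H\"older continuous manifold away from a smaller set \cite{HL90,LW}. Tangent maps into analytic targets are unique at isolated singularities with a smooth link \cite{Simon83}, and this fails for smooth targets \cite{White}. Minimality matters too, since stationary harmonic maps can have much larger singular sets \cite{JLY}.

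The closest earlier work is \textsc{Simon}'s theory of cylindrical tangent cones of minimal submanifolds \cite{Simon93}. It gives $C^{1,\alpha}$ regularity of the singular set under two assumptions: the singular set has \emph{no gaps}, and the Jacobi fields of the link are \emph{integrable}. Integrability holds for harmonic spheres in surfaces but fails for some analytic targets \cite{GW}. Without it, a map may approach its tangent map only at a logarithmic rate, so that its distance to cylinders does not decay like a power. Theorems \ref{thm:structure} and \ref{thm:criterion} dispense with integrability, and theorem \ref{thm:structure} assumes nothing about gaps.

\medskip

Our proof does not estimate the distance from $u$ to cylinders. It estimates the derivative of $u$ \emph{along} the defect, which is an exact Jacobi field of $u$ and does not see the slow evolution of the link. We blow up this derivative at an almost extremal point of a weighted supremum, in the manner of \cite{Simon97}; the weight prevents concentration on the defect. The limit is a Jacobi field of a cylinder, with two boundary conditions on the axis. One comes from stationarity, as in \cite{Simon93}. The other comes from comparing two cross-sections of $u$ down to a scale much smaller than that of the blow-up. Here we use the \L ojasiewicz inequality on cross-sections, an idea from \cite{Simon95}. A Liouville theorem then gives the regularity of defects without gaps (section \ref{sec:flat}). In section \ref{sec:gaps} we show by a linking argument that a portion of the singular set of full topological dimension must somewhere be free of gaps.

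We do not prove that $\Sing u\setminus\Gamma_u$ is $\mathcal H^m$-negligible outside the cases of theorem \ref{thm:lines}(ii), and our constants are not uniform as $p\nearrow2$. Smooth targets that are not analytic are treated in section \ref{sec:smooth}.

\section{Setting: cylinders, Jacobi fields and flat defects}\label{sec:setting}

Throughout the paper,
\[
 d\doteq k-p\in(0,1],\qquad \sigma\doteq\tfrac14\min(d,1-\alpha).
\]
We write $X=(x,y)\in\R^k\times\R^m$, and $x=r\omega$ with $\omega\in\Sph^{k-1}$. The rescalings of a map $u$ and of a set $Z$ are $u_{b,r}\doteq u(b+r\,\cdot)$ and $Z_{b,r}\doteq(Z-b)/r$. Planes are linear subspaces, and $|L-L'|$ is the norm of the difference of the orthogonal projections on $L$ and $L'$.

\subsection{Densities and tangent maps}

Minimizers are weak solutions of
\[
 \mathcal P(u)\doteq\Div(|Du|^{p-2}Du)+|Du|^{p-2}A(u)(Du,Du)=0,
\]
where $A$ is the second fundamental form of $\N$. We use the following classical facts \cite{SU,HL87,Luckhaus}; see also \cite{SimonBook,NVV}.

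\begin{proposition}\label{prop:classical}
Minimizers have the following properties.
\begin{enumerate}[(i)]
\item The stress-energy tensor $T=|Du|^p\,\mathrm{Id}-p|Du|^{p-2}Du^{\mathsf T}Du$ is divergence free. The function $\theta_u(a,\cdot)$ is nondecreasing, and it is constant if and only if $u$ is homogeneous of degree $0$ about $a$. One has $\Theta_u(a)>0$ if and only if $a\in\Sing u$.
\item Every sequence of minimizers $u_j$ with locally bounded energies has a subsequence converging in $W^{1,p}_\loc$ to a minimizer $u$. Outside $\Sing u$, the convergence holds in $C^{1,\beta}_\loc$ for some $\beta>0$. If $a_j\to a$, then $\limsup_j\Theta_{u_j}(a_j)\le\Theta_u(a)$.
\item If $\varphi$ is a nonconstant homogeneous minimizer on $\R^n$, its \emph{spine} $\{\Theta_\varphi\ge\Theta_\varphi(0)\}$ is a plane of dimension at most $m$ along which $\varphi$ is invariant. If this dimension is $m$, then $\varphi$ is a cylinder, its link is smooth, and $x\mapsto\varphi(x/|x|)$ is a minimizer on $\R^k$.
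\item The Hausdorff dimensions of $\Sing u$ and of $\Sing u\setminus\Top u$ are at most $m$ and $m-1$ respectively.
\end{enumerate}
\end{proposition}

By Schauder theory, the convergence in (ii) is smooth near every point outside $\Sing u$ at which $p=2$ or $Du\ne0$. This applies to every point off the spine of a cylinder, since closed geodesics have constant speed. In particular the cylinders of a given density form a compact set, on which convergence means smooth convergence of the links up to rotations.

\subsection{Jacobi fields}

Let $\varphi$ be a cylinder with spine $\{0\}\times\R^m$. Its link, also written $\varphi$, is a critical point of
\[
 \F(w)\doteq\int_{\Sph^{k-1}}\frac{|D_\omega w|^p}{p}.
\]
Both for $p<2$ and for $p=2$, the quantity $c_\varphi\doteq|D_\omega\varphi|^{p-2}$ is a positive constant and $\Delta_\omega\varphi$ is normal to $\N$. We write the Hessian of $\F$ at $\varphi$ as $c_\varphi\J$, where $\J$ is a self-adjoint elliptic operator on the sections of $\varphi^*T\N$ over $\Sph^{k-1}$. Since $\partial_r\varphi=0$ and $D_y\varphi=0$, the second variation of the $p$-energy at the cylinder is
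\[
 c_\varphi\int\bigl(|\partial_rJ|^2+|D_yJ|^2+r^{-2}\J J\cdot J\bigr)\,r^{d+1}\dd r\dd\omega\dd y .
\]
The \emph{Jacobi fields}, that is, the tangent solutions on $\{r>0\}$ of the linearized equation, are thus the solutions of
\begin{equation}\label{eq:jacobi}
 \partial_r^2J+\frac{d+1}{r}\partial_rJ+\Delta_yJ-\frac{\J J}{r^2}=0.
\end{equation}
By minimality and the sharpness of Hardy's inequality
\begin{equation}\label{eq:hardy}
 \frac{d^2}4\int_0^\infty f^2\,r^{d-1}\dd r\le\int_0^\infty (f')^2\,r^{d+1}\dd r,
\end{equation}
every eigenvalue $\kappa$ of $\J$ satisfies $\kappa\ge-d^2/4$. The solutions $\mu$ of $\mu(\mu+d)=\kappa$ are the \emph{indicial roots} of $\varphi$; they form a discrete subset of $\R$. If a Jacobi field does not depend on $y$, its component along an eigensection is a combination of the two corresponding powers $r^\mu$, or of $r^{-d/2}$ and $r^{-d/2}\log r$.

Translations give the Jacobi fields $\partial_{x_i}\varphi=\tau_i(\omega)/r$, $i=1,\dots,k$, so that $\J\tau_i=(1-d)\tau_i$. The $\tau_i$ are linearly independent, because the spine has dimension $m$.

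\subsection{Flatness and excess}

The next definition expresses the absence of gaps. Let $\C$ be a compact set of cylinders.

\begin{definition}\label{def:flat}
Let $u:\Omega\to\N$ be a minimizer, let $Z\subset\Omega$ be relatively closed and let $a\in Z$. The pair $(u,Z)$ is \emph{$\delta$-flat in $B(a;\rho)$}, with respect to $\C$, if for every $b\in Z\cap B(a;\rho)$ and $r\in(0,\rho]$ one has $B(b;r/\delta)\subset\Omega$ and there is $\varphi\in\C$, with spine $L$, such that
\begin{enumerate}[(a)]
\item $\|u_{b,r}-\varphi\|_{W^{1,p}(B(0;1/\delta))}\le\delta$,
\item in $B(0;1/\delta)$, every point of $Z_{b,r}$ is within $\delta$ of $L$, and every point of $L$ is within $\delta$ of $Z_{b,r}$.
\end{enumerate}
\end{definition}

For such a pair we set $s(X)\doteq\dist(X,Z)$ and $W(b,r)\doteq\{X\in B(b;r):s(X)\ge r/4\}$, and we define the \emph{excess}
\[
 E(b,r)\doteq\min_{\dim L=m}\Bigl(\sup_{X\in W(b,r)}r\,\bigl|Du(X)|_L\bigr|+\sup_{b'\in Z\cap B(b;r)}\frac{\dist(b'-b,L)}{r}\Bigr).
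\]
We denote by $L(b,r)$ a plane achieving the minimum. Every $X\notin Z$ belongs to $W(b,2s(X))$, where $b$ is a nearest point of $Z$.

\begin{lemma}\label{lem:flat}
If $\delta$ is small enough and $(u,Z)$ is $\delta$-flat in $B(a;\rho)$, then the following holds, with constants depending only on $n$, $p$, $\alpha$, $\N$ and $\C$.
\begin{enumerate}[(i)]
\item In $B(a;\rho/2)$ one has $\Sing u=Z$. At every other point $X$ of this ball, $|Du|\ge c/s$ if $p<2$, and for every $l\ge1$ and $v\in\R^n$,
\[
 |D^lu(X)|\le C_l\,s^{-l},\qquad |D^l\partial_vu(X)|\le C_l\,s^{-l}\sup_{B(X;s/2)}|\partial_vu| .
\]
\item If $b\in Z$, $B(b;4r)\subset B(a;\rho)$ and $t\le r$, then $|\{s<t\}\cap B(b;r)|\le Cr^n(t/r)^{k-\sigma}$.
\item The excess $E(b,r)$ tends to $0$ with $\delta$, uniformly in $b\in Z\cap B(a;\rho)$ and $r\le\rho$. If moreover $b'\in Z\cap B(a;\rho)$, $B(b';r')\subset B(b;r)$ and $r'\ge r/4$, then
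\[
 |L(b,r)-L(b',r')|\le C\bigl(E(b,r)+E(b',r')\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of lemma \ref{lem:flat}]
Points of $Z\cap B(a;\rho)$ have positive density by (a). Let $X\in B(a;\rho/2)\setminus Z$ and let $b$ be a nearest point of $Z$. At scale $s(X)$ about $b$, the ball $B(X;3s/4)$ stays away from the spine by (b). By proposition \ref{prop:classical}(ii) and the compactness of $\C$, the rescaled map is $C^{1,\beta}$-close to a cylinder there. Schauder estimates for $u$, and for the linear elliptic system satisfied by $\partial_vu$, give (i). The same argument gives the first claim in (iii).

By (b), if $\delta\le\delta'$, then $Z\cap B(b;r)$ is covered by $C\delta'^{-m}$ balls of radius $\delta'r$ centered on $Z$. We fix $\delta'$ with $C\le\delta'^{-\sigma}$ and iterate to get (ii).

Finally, by (b) there are $m$ points of $Z\cap B(b';r')$ whose differences with $b'$, divided by $r'/2$, form an almost orthonormal family. These vectors lie within $CE(b,r)$ of $L(b,r)$ and within $CE(b',r')$ of $L(b',r')$. This proves (iii).
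\end{proof}

\section{Drift of the cross-sections}\label{sec:drift}

If $\N$ is analytic and $\varphi$ is the link of a cylinder, the integrand of $\F$ is analytic and elliptic near $\varphi$. The \L ojasiewicz--Simon inequality \cite[Theorem 3]{Simon83} then provides $\vartheta\in(0,1/2]$ and $\varrho>0$ such that
\begin{equation}\label{eq:LS}
 |\F(w)-\F(\varphi)|^{1-\vartheta}\le C\|\nabla\F(w)\|_{L^2}\qquad\text{if }\|w-\varphi\|_{C^3}\le\varrho,
\end{equation}
where $\nabla\F$ is the $L^2$ gradient. We need a version of \textsc{Simon}'s convergence argument that tolerates errors at both ends of a long annulus.

\begin{lemma}\label{lem:drift}
Let $\N$ be analytic, $\varsigma>0$, $\rho_j\in[0,1)$ and $\varepsilon_j\searrow0$. Let $w_j:\{x\in\R^k:\rho_j<|x|\le1\}\to\N$ be smooth maps such that, for every $l$,
\[
 r^l|D^lw_j|\le C_l,\qquad r^{p+l}|D^l\mathcal P(w_j)|\le C_l\,\varepsilon_j\bigl(r^\varsigma+(\rho_j/r)^\varsigma\bigr),
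\]
and such that $r|Dw_j|\ge c>0$ if $p<2$. If $\sup r|\partial_rw_j|\to0$ and $w_j|_{\Sph^{k-1}}$ converges to the link $\varphi$ of a cylinder, then
\[
 \sup_x|w_j(x)-\varphi(x/|x|)|\to0.
\]
\end{lemma}

\begin{proof}[Proof of lemma \ref{lem:drift}]
Set $t_0=\log\rho_j\in[-\infty,0)$, $w(t)=w_j(\e^t\,\cdot)$ and $\varepsilon(t)=\varepsilon_j(\e^{\varsigma t}+\e^{\varsigma(t_0-t)})$. Let $\bar D=(\partial_t,D_\omega)$ and $\dot w=\partial_tw$. Modulo vectors normal to $\N$,
\begin{equation}\label{eq:cyl}
 \partial_t(|\bar Dw|^{p-2}\dot w)+d\,|\bar Dw|^{p-2}\dot w+\Div_\omega(|\bar Dw|^{p-2}D_\omega w)=f,
\end{equation}
where $f$ and its derivatives are $O(\varepsilon(t))$. By interpolation, $\|\dot w(t)\|_{C^3}\to0$ uniformly in $t$ and $\|w(0)-\varphi\|_{C^3}\to0$ as $j\to\infty$. Let $(t_*,0]$ be the largest interval on which $\|w(t)-\varphi\|_{C^3}<\varrho$. For $t\in(t_*+1,-1)$ we define
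\[
 a(t)^2\doteq\int_{t-1}^{t+1}\bigl(\|\dot w\|_{L^2}^2+\varepsilon^2\bigr),
\]
which tends to $0$ uniformly. Differentiating the equation in $t$ gives a linear elliptic system for $\dot w$. Hence the derivatives of $\dot w$ up to order $3$ at time $t$ are bounded by $Ca(t)$. By \eqref{eq:cyl}, $\|\nabla\F(w(t))\|_{L^2}\le Ca(t)$.

Consider
\[
 H(t)\doteq\int_{\Sph^{k-1}}\Bigl(\frac{|\bar Dw|^p}{p}-|\bar Dw|^{p-2}|\dot w|^2\Bigr)-\F(\varphi).
\]
By \eqref{eq:cyl}, $H'=\int(d\,|\bar Dw|^{p-2}|\dot w|^2-f\cdot\dot w)\ge c\|\dot w\|_{L^2}^2-C\varepsilon^2$. For a large constant $C_1$, the function $G(t)\doteq H(t)+C_1\int_{t_0/2}^t\varepsilon^2$ is therefore increasing, and
\[
 \Delta(t)\doteq G(t+1)-G(t-1)\ge c\,a(t)^2 .
\]
On the other hand $|\int_{t_0/2}^t\varepsilon^2|\le C\varepsilon(t)^2$ and $H(t)=\F(w(t))-\F(\varphi)+O(a(t)^2)$. Thus $|G(t)|^{1-\vartheta}\le Ca(t)$ by \eqref{eq:LS}. With $\Phi(z)\doteq|z|^{\vartheta-1}z$, we obtain
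\[
 \Phi(G(t+1))-\Phi(G(t-1))\ge\frac{\vartheta\,\Delta(t)}{(|G(t)|+\Delta(t))^{1-\vartheta}}\ge c\min\bigl(a(t)^{2\vartheta},a(t)\bigr)\ge c\,a(t).
\]
Integrating in $t$, we get
\[
 \int_{t_*+1}^{-1}\|\dot w\|_{C^3}\le C\sup_{(t_*,0]}|G|^\vartheta\to0 .
\]
The two remaining unit intervals also contribute $o(1)$, so that $\|w(t)-\varphi\|_{C^3}\to0$ uniformly on $(t_*,0]$. For large $j$ this forces $t_*=t_0$.
\end{proof}

\section{Regularity of flat defects}\label{sec:flat}

The goal of this section is the following statement.

\begin{proposition}\label{prop:epsreg}
Let $\N$ be analytic and let $\C$ be a compact set of cylinders. There exists $\delta>0$ such that, if $(u,Z)$ is $\delta$-flat in $B(a;\rho)$, then $\Sing u\cap B(a;\rho/4)\subset\Gamma_u$.
\end{proposition}

\subsection{A Liouville theorem}

\begin{proposition}\label{prop:liouville}
Let $\varphi$ be a cylinder with spine $\{0\}\times\R^m$ and let $\sigma'\in(\sigma,2\sigma)$. Let $V$ be a smooth map on $\{r>0\}$, with $V(x,0)=0$, such that each $J_\beta\doteq\partial_{y_\beta}V$ is a Jacobi field. Assume that
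\begin{enumerate}[(a)]
\item $|J_\beta(X)|\le Cr^{-1}\bigl(r^{-\sigma}+(1+|X|)^\alpha\bigr)$;
\item for every $R$ and $|y|\le R$ there is $h\in\R^k$ such that
\[
 |V(x,y)+h\cdot D_x\varphi(x)|\le C_R\,r^{-\sigma'}\qquad\text{for }0<r\le1;
\]
\item for all $i$, $\beta$ and $\zeta\in C_c^\infty(\R^m)$, one has $\liminf_{r\to0}r^{d-1}|\psi'(r)|=0$, where
\[
 \psi(r)\doteq r\int_{\R^m}\int_{\Sph^{k-1}}J_\beta(r\omega,y)\cdot\tau_i(\omega)\,\zeta(y)\dd\omega\dd y .
\]
\end{enumerate}
Then $V(x,y)=(My)\cdot D_x\varphi(x)$ for some linear map $M:\R^m\to\R^k$.
\end{proposition}

\begin{proof}[Proof of proposition \ref{prop:liouville}]
Let $\xi$ be an eigensection of $\J$ with eigenvalue $\kappa$, which either is one of the $\tau_i$ or is orthogonal to all of them. Given $\zeta\in C_c^\infty(\R^m)$, set
\[
 g(r,y)\doteq\int_{\R^m}\int_{\Sph^{k-1}}J_\beta(r\omega,y')\cdot\xi(\omega)\,\zeta(y-y')\dd\omega\dd y' .
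\]
The derivatives of $g$ in $y$ have the same form as $g$. They all satisfy the bound in (a) and
\begin{equation}\label{eq:mode}
 \partial_r^2g+\frac{d+1}r\partial_rg+\Delta_yg-\frac{\kappa}{r^2}g=0 .
\end{equation}
We claim that, for every smooth cutoff function $\chi(r,y)$ with bounded support in $\{r\ge0\}$,
\begin{equation}\label{eq:caccioppoli}
 \int|D_y(\chi g)|^2\,r^{d+1}\dd r\dd y\le\int g^2|D\chi|^2\,r^{d+1}\dd r\dd y .
\end{equation}

Assume first that $\xi$ is orthogonal to the $\tau_i$. We move the derivative $\partial_{y_\beta}$ onto $\zeta$ and use (b). This shows that $g$ and $\Delta_yg$ are $O(r^{-\sigma'})$ as $r\to0$, locally uniformly in $y$. By \eqref{eq:mode} and interpolation on dyadic intervals, so is $r\partial_rg$. Since $2\sigma'<d$, we can multiply \eqref{eq:mode} by $\chi^2g\,r^{d+1}$ and integrate by parts, with convergent integrals and no boundary term:
\[
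 \int\bigl(|D(\chi g)|^2+\kappa r^{-2}\chi^2g^2\bigr)r^{d+1}=\int g^2|D\chi|^2r^{d+1}.
\]
Then \eqref{eq:caccioppoli} follows from \eqref{eq:hardy} and $\kappa\ge-d^2/4$.

Assume next that $\xi=\tau_i$, so that $\kappa=1-d$. The function $\psi\doteq rg$ satisfies
\begin{equation}\label{eq:psi}
 \partial_r(r^{d-1}\partial_r\psi)+r^{d-1}\Delta_y\psi=0 .
\end{equation}
By (a), $\psi$ and $\Delta_y\psi$ are $O(r^{-\sigma})$. Hence $r^{d-1}\partial_r\psi$ has a limit as $r\to0$, which vanishes by (c), and $r^{d-1}\partial_r\psi=O(r^{d-\sigma})$. Multiplying \eqref{eq:psi} by $\chi^2\psi$, we again have no boundary term, and $\int|D(\chi\psi)|^2r^{d-1}=\int\psi^2|D\chi|^2r^{d-1}$. This proves \eqref{eq:caccioppoli}.

Let $Q_R\doteq\{r<R,\ |y|<R\}$. By (a), $\int_{Q_R}g^2r^{d+1}\le CR^{m+d+2\alpha}$ for $R\ge1$. Applying \eqref{eq:caccioppoli} to the successive derivatives of $g$ in $y$, we get
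\[
 \int_{Q_R}|D_y^lg|^2r^{d+1}\le C_lR^{m+d+2\alpha-2l}.
\]
For $l$ large and $R\to\infty$, this shows that $g$ is a polynomial in $y$. By (a) and $\alpha<1$, it does not depend on $y$.

In the first case, $g$ is then a combination of two powers of $r$, possibly with a logarithm. It is $O(r^{-\sigma'})$ at $0$ and $O(r^{\alpha-1})$ at infinity. Since $\alpha-1<-\sigma'$, it vanishes. In the second case $r^{d-1}\partial_r\psi$ is constant, hence zero, and $g$ is a multiple of $1/r$. As $\xi$ and $\zeta$ are arbitrary, each $J_\beta$ is a constant linear combination of the fields $\partial_{x_i}\varphi$.
\end{proof}

When $p<2$, equation \eqref{eq:psi} is the extension problem for $(-\Delta_y)^{p/2}$ \cite{CS}. Condition (c) thus says that, to first order, the displacement of the defect is annihilated by a fractional Laplacian.

\subsection{Decay of the excess}

\begin{proposition}\label{prop:decay}
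Let $\N$ and $\C$ be as in proposition \ref{prop:epsreg}. If $\delta$ is small enough and $(u,Z)$ is $\delta$-flat in $B(a;\rho)$, then
\[
 E(b,r)\le(r/\rho_b)^\alpha\qquad\text{for all }b\in Z\cap B(a;\rho)\text{ and }0<r\le\rho_b\doteq\rho-|b-a|.
\]
\end{proposition}

\begin{proof}[Proof of proposition \ref{prop:decay}]
Otherwise there are $\delta_j$-flat pairs $(u_j,Z_j)$ with $\delta_j\to0$, and numbers $\varepsilon_j>0$, such that
\[
 K_j\doteq\sup_{b,r}\frac{E(b,r)}{(r/\rho_b)^\alpha+\varepsilon_j(r/\rho_b)^{-\sigma}}>1 .
\]
The supremum is finite, because the denominator is at least $\varepsilon_j$. We pass freely to subsequences.

\emph{Step 1: normalization.} Choose $(b_j,r_j)$ at which the quotient exceeds $K_j/2$, and set $E_j\doteq E(b_j,r_j)>0$. By lemma \ref{lem:flat}(iii), $E_j\to0$, and therefore $r_j/\rho_{b_j}\to0$. After a similarity of $\R^n$ we can assume that $(b_j,r_j)=(0,1)$ and $L(0,1)=\{0\}\times\R^m$. The pairs are now $\delta_j$-flat in balls that exhaust $\R^n$. The maps $u_j$ converge to a cylinder $\varphi$ with spine $\{0\}\times\R^m$, smoothly off the spine, and the sets $Z_j$ converge to the spine.

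Let $R\ge1$. By the choice of $(b_j,r_j)$, for large $j$ we have
\begin{equation}\label{eq:allscales}
 E(b,r)\le4E_j(r^\alpha+r^{-\sigma})\qquad\text{for }b\in Z_j\cap B(0;R),\ 0<r\le R .
\end{equation}
We apply lemma \ref{lem:flat}(iii) along dyadic scales, going up from $(0,1)$ to $(0,2R)$ and then down from $(b,R)$ to $(b,r)$. For the same $b$ and $r$ and for large $j$, this gives
\begin{equation}\label{eq:tilt}
 |L(b,r)-L(0,1)|\le CE_j(r^{-\sigma}+R^\alpha),
\end{equation}
with $C$ independent of $R$. Together with lemma \ref{lem:flat}(i), these estimates yield, for large $j$,
\begin{align}
 |D^lD_yu_j|&\le C_lE_j\,s^{-1-l}(s^{-\sigma}+R^\alpha)&&\text{in }B(0;R)\setminus Z_j,\label{eq:Dy}\\
 |x|&\le C_RE_j&&\text{for }(x,y)\in Z_j\cap B(0;R).\label{eq:height}
\end{align}
Consequently the maps
\[
 V_j(x,y)\doteq\frac{u_j(x,y)-u_j(x,0)}{E_j}
\]
converge smoothly on compact subsets of $\{r>0\}$ to some $V$. Each $\partial_{y_\beta}u_j$ is tangent to $\N$ and solves the equation linearized at $u_j$. Hence $J_\beta\doteq\partial_{y_\beta}V$ is a Jacobi field of $\varphi$. Condition (a) of proposition \ref{prop:liouville} follows from \eqref{eq:Dy}.

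\emph{Step 2: comparison of two cross-sections.} Fix $\sigma'\in(\sigma,2\sigma)$ such that $-\sigma'$ is not an indicial root of $\varphi$, and set $\rho_j\doteq E_j^{1/\sigma'}$. For $b\in Z_j$ and $x\in\R^k$, let $w_j^b(x)\doteq u_j(b+(x,0))$. We claim that, for every $R$ and all large $j$,
\begin{equation}\label{eq:sections}
 |w_j^b(x)-w_j^0(x)|\le C_RE_j|x|^{-\sigma'}\qquad\text{for }b\in Z_j\cap B(0;R),\ \rho_j\le|x|\le1 .
\end{equation}

We first describe these cross-sections. Since $E_j\rho_j^{-\sigma}\to0$, the estimates \eqref{eq:allscales} and \eqref{eq:tilt} show that at all scales $r\in[\rho_j,2]$ about $b$ the set $Z_j$ is uniformly close to $b+\{0\}\times\R^m$. Thus $s(b+(x,0))\ge|x|/2$ in the range of \eqref{eq:sections}. By flatness, at each of these scales $w_j^b$ is smoothly close to a cylinder with spine $\{0\}\times\R^m$. In particular $\sup r|\partial_rw_j^b|\to0$. Every term in the difference between $\mathcal P(w_j^b)$ and $\mathcal P(u_j)=0$ contains $D_yu_j$ or one of its derivatives as a factor. Hence, by \eqref{eq:Dy},
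\begin{equation}\label{eq:error}
 r^{p+l}|D^l\mathcal P(w_j^b)|\le C_{l,R}\,E_jr^{-\sigma}=C_{l,R}\,(E_j\rho_j^{-\sigma})(\rho_j/r)^\sigma .
\end{equation}
By lemma \ref{lem:drift},
\begin{equation}\label{eq:nodrift}
 \sup\bigl\{|w_j^b(x)-\varphi(x/|x|)|:b\in Z_j\cap B(0;R),\ \rho_j\le|x|\le1\bigr\}\to0 .
\end{equation}

Suppose now that \eqref{eq:sections} fails. Then there are $b_j\in Z_j\cap B(0;R)$ such that $v_j\doteq w_j^{b_j}-w_j^0$ satisfies
\[
 \Lambda_j\doteq\max_{\rho_j\le|x|\le1}\frac{|x|^{\sigma'}|v_j(x)|}{E_j}\to\infty .
\]
Let $t_j$ be a radius at which the maximum is attained, and set $\epsilon_j\doteq\max_{|x|=t_j}|v_j|=\Lambda_jE_jt_j^{-\sigma'}$. Since $\epsilon_j\le\diam\N$, we have $t_j/\rho_j\to\infty$. By \eqref{eq:Dy} and \eqref{eq:height},
\begin{equation}\label{eq:outer}
 |v_j(x)|\le C_RE_j\qquad\text{for }1/2\le|x|\le1,
\end{equation}
so that $t_j<1/2$. The maps $\tilde v_j\doteq v_j(t_j\,\cdot)/\epsilon_j$ satisfy
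\[
 |\tilde v_j(x)|\le|x|^{-\sigma'}\quad\text{for }\rho_j/t_j\le|x|\le1/t_j,\qquad\max_{|x|=1}|\tilde v_j|=1 .
\]
By \eqref{eq:nodrift}, both $w_j^{b_j}(t_j\,\cdot)$ and $w_j^0(t_j\,\cdot)$ converge to $\varphi$. Subtracting their equations, we see that $\tilde v_j$ solves a linear elliptic system whose coefficients converge to those of the equation linearized at $\varphi$. By \eqref{eq:error}, its right-hand side is locally of order
\[
 E_jt_j^{-\sigma}/\epsilon_j=t_j^{\sigma'-\sigma}/\Lambda_j\to0 .
\]
Hence $\tilde v_j$ converges to a nonzero Jacobi field $\tilde v$ of $\varphi$, independent of $y$.

If $t_j\to t>0$, then $\tilde v$ vanishes for $1/(2t)<|x|<1/t$ by \eqref{eq:outer}. Its components along the eigensections of $\J$ solve ordinary differential equations, so $\tilde v=0$. If $t_j\to0$, then $|\tilde v|\le|x|^{-\sigma'}$ on the whole of $\R^k\setminus\{0\}$, and $\tilde v=0$ because $-\sigma'$ is not an indicial root. Both cases are contradictory, and \eqref{eq:sections} is proved.

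Consider any points $(x_j,y_j)\in Z_j$ converging to $(0,y)$, with $|y|<R$. Such points exist for every $y$. By \eqref{eq:height}, a subsequence of $x_j/E_j$ converges to some $h\in\R^k$. Dividing \eqref{eq:sections} by $E_j$ and letting $j\to\infty$, we get
\begin{equation}\label{eq:condb}
 |V(x,y)+h\cdot D_x\varphi(x)|\le C_R|x|^{-\sigma'}\qquad\text{for }0<|x|\le1 .
\end{equation}
This is condition (b).

\emph{Step 3: stationarity.} Let $\chi$ be a smooth nonincreasing function, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and let $\chi_t\doteq\chi(\cdot/t)$ for $t\in(0,1)$. Let $T$ be the stress-energy tensor of $u_j$, and let $T_{x_ir}\doteq\sum_l\omega_lT_{x_ix_l}$. We test $\Div T=0$ with the vector field $\chi_t(r)\,\partial_{y_\beta}\zeta(y)\,\partial_{x_i}$. After an integration by parts in $y_\beta$ on $\{t/2<r<t\}$, where $u_j$ is smooth, we obtain
\begin{equation}\label{eq:stationary}
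 \int(\partial_{y_\beta}T_{x_ir})\,\chi_t'\,\zeta=\sum_\gamma\int T_{x_iy_\gamma}\,\chi_t\,\partial_{y_\gamma}\partial_{y_\beta}\zeta .
\end{equation}
By \eqref{eq:Dy} and lemma \ref{lem:flat}(i),
\[
 |T_{x_iy_\gamma}|\le p|Du_j|^{p-1}|D_yu_j|\le CE_j\,s^{-p-\sigma}
\]
on the support of the integrand, where moreover $s<2t$ for large $j$. By lemma \ref{lem:flat}(ii), the right-hand side of \eqref{eq:stationary} is bounded by $CE_jt^{d-2\sigma}$.

Since $\partial_r\varphi=0$, the functions $\partial_{y_\beta}T_{x_ir}/E_j$ converge on $\{r>0\}$ to
\[
 \dot T\doteq p|D\varphi|^{p-2}\bigl(\omega_i\,D\varphi:DJ_\beta-\partial_{x_i}\varphi\cdot\partial_rJ_\beta\bigr).
\]
As $\Delta_\omega\varphi$ is normal to $\N$ and $J_\beta$ is tangent to $\N$, we have $\int_{\Sph^{k-1}}\omega_iD_\omega\varphi:D_\omega J_\beta=-\int_{\Sph^{k-1}}\tau_i\cdot J_\beta$. Therefore
\[
 \int_{|x|=r}\dot T=-p\,c_\varphi\,r^{d-1}\,\partial_r\Bigl(r\int_{\Sph^{k-1}}\tau_i\cdot J_\beta\dd\omega\Bigr).
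\]
In the limit, \eqref{eq:stationary} thus gives $|\int\chi_t'\,r^{d-1}\psi'\dd r|\le Ct^{d-2\sigma}$, with $\psi$ as in condition (c). Since $-\chi_t'$ is a probability density on $(t/2,t)$, condition (c) follows from the mean value theorem.

\emph{Step 4: conclusion.} By proposition \ref{prop:liouville}, $V=(My)\cdot D_x\varphi$. Let $L_j\doteq\{(-E_jMy,y):y\in\R^m\}$. Then $Du_j|_{L_j}=o(E_j)$ uniformly on $W(0,1)$.

In \eqref{eq:condb}, the left-hand side is now $|(My+h)\cdot D_x\varphi|$. It is homogeneous of degree $-1$ in $x$, so it vanishes. As the $\tau_i$ are independent, $h=-My$. The points $(x_j,y_j)$ being arbitrary, $Z_j\cap B(0;1)$ lies within $o(E_j)$ of $L_j$. Altogether $E_j=E(0,1)=o(E_j)$, which is absurd.
\end{proof}

\subsection{Proof of proposition \ref{prop:epsreg}}

We scale so that $\rho=1$. By lemma \ref{lem:flat}(i), $\Sing u=Z$ in $B(a;1/2)$. By proposition \ref{prop:decay} and lemma \ref{lem:flat}(iii), for $b\in Z\cap B(a;1/2)$ the planes $L(b,r)$ converge to a plane $L_b$, with $|L(b,r)-L_b|\le Cr^\alpha$. For nearby points $b,b'$ of this set,
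\begin{equation}\label{eq:whitney}
 |L_b-L_{b'}|\le C|b-b'|^\alpha,\qquad\dist(b'-b,L_b)\le C|b-b'|^{1+\alpha}.
\end{equation}
Near any $b_0\in Z\cap B(a;1/4)$, the set $Z$ is thus the graph of a Lipschitz function with small constant over a subset $D$ of $b_0+L_{b_0}$.

The set $D$ is a neighborhood of $b_0$ in this plane. Otherwise some small open disk disjoint from $D$ would touch $D$ at the projection of a point $b\in Z$ close to $b_0$. This is incompatible with condition (b) of definition \ref{def:flat} at small scales about $b$. By \eqref{eq:whitney}, the function is of class $C^{1,\alpha}$, and $L_b$ is the tangent plane of $Z$ at $b$.

Fix $b\in Z\cap B(a;1/4)$ and choose coordinates in which $L_b=\{0\}\times\R^m$. The decay of the excess gives $|D^lD_yu(X)|\le C_l|X-b|^\alpha s^{-1-l}$ near $b$. Hence every tangent map at $b$ is a cylinder with spine $L_b$. Let $u_{b,r_j}\to\varphi$ be one of them, and set $w_j(x)\doteq u(b+r_j(x,0))$ for $0<|x|\le1$. As for \eqref{eq:error}, we have $r^{p+l}|D^l\mathcal P(w_j)|\le C_lr_j^\alpha r^\alpha$. Moreover $\sup r|\partial_rw_j|\to0$, because all tangent maps at $b$ are homogeneous. Lemma \ref{lem:drift} with $\rho_j=0$ shows that $\varphi$ is the only tangent map at $b$.\qed

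\section{Absence of gaps}\label{sec:gaps}

\subsection{Linked sets}

In this subsection $Z\subset\R^n$ is closed, and $\eta>0$ is a small constant depending only on $n$.

\begin{definition}
Let $b\in Z$ and $r>0$. An $m$-plane $L$ is \emph{admissible} at $(b,r)$ if $Z\cap B(b;r)$ is contained in the tube $\{X:\dist(X-b,L)\le\eta r\}$. The set $Z$ is \emph{thin} at $(b,r)$ if there is an admissible plane. It is \emph{linked} at $(b,r)$ if, for some admissible plane $L$, the sphere
\[
 \Sigma(b,r,L)\doteq\{b+z:z\in L^\perp,\ |z|=r/4\}
\]
is not homotopic to a constant in $B(b;r)\setminus Z$.
\end{definition}

Linking propagates to smaller scales and excludes gaps.

\begin{lemma}\label{lem:persist}
Assume that $Z$ is linked at $(0,1)$, and thin at $(b,r)$ for all $b\in Z\cap B(0;1)$ and $r\le1$. Let $b\in Z\cap B(0;1/4)$ and $r\le1/2$, and let $L$ be admissible at $(b,r)$. Then the orthogonal projection of $(Z-b)\cap B(0;r)$ on $L$ contains $L\cap B(0;r/2)$.
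\end{lemma}

\begin{proof}[Proof of lemma \ref{lem:persist}]
Suppose that $Z$ is linked at some $(b,r)$, with plane $L$ and sphere $\Sigma$. For $y\in L$ with $|y|<r/2$, the sphere $\Sigma+y$ is homotopic to $\Sigma$ in $B(b;r)$ outside the tube. The flat $k$-disk that it bounds must therefore meet $Z$. This is the projection property at $(b,r)$.

Let now $b'\in Z\cap B(b;r/4)$ and $r'\in[r/4,r/2]$, and let $L'$ be admissible at $(b',r')$. For every $y\in L$ with $|y|\le r/8$, we have just found a point of $Z$ within $2\eta r$ of $b'+y$. Hence $|L-L'|\le C\eta$. For small $\eta$, the sphere $\Sigma(b',r',L')$ is then homotopic to $\Sigma$ in $B(b;r)$ outside the tube. It is thus not homotopic to a constant in $B(b';r')\setminus Z$, and $Z$ is linked at $(b',r')$ with the plane $L'$. The lemma follows by induction on the scale.
\end{proof}

The next lemma produces a linked ball from an assumption on the topological dimension $\dim Z$ alone.

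\begin{lemma}\label{lem:dimension}
Let $Z$ be compact with $\dim Z=m$. If $Z$ is thin at $(b,r)$ for all $b\in Z$ and all $r\le r_0$, then for every sufficiently small $r$ there is $b\in Z$ such that $Z$ is linked at $(b,r)$.
\end{lemma}

\begin{proof}[Proof of lemma \ref{lem:dimension}]
By Alexandroff's cohomological characterization of dimension \cite[Chapter VIII]{HW}, there is a closed set $A\subset Z$ with $\check H^m(Z,A;\Z)\ne0$. Let $U\doteq\R^n\setminus A$. By Alexander duality \cite[Section 6.2]{Spanier}, there is a nonzero class in $H_k(U,U\setminus Z;\Z)$.

We take a fixed periodic triangulation of $\R^n$ and scale it so that its simplices have diameter at most $t\doteq r/4$. If $r$ is small, the class is represented by a simplicial chain $c$ whose support is at distance more than $10t$ from $A$, and such that the support of $\partial c$ is at distance more than $t$ from $Z$. Call a $k$-simplex $\Delta$ of $c$ \emph{near} if $\dist(\Delta,Z)\le t$. For each near simplex, choose $b_\Delta\in Z$ within $t$ of $\Delta$, and a plane $L_\Delta$ admissible at $(b_\Delta,r)$.

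Move the vertices of $c$ independently, each to a uniformly distributed point of the ball of radius $t$ around it. We obtain affine simplices $\Delta'$ and a singular chain $c'$ in the same class. If $\Delta$ is not near, then $\Delta'$ misses $Z$. If $\Delta$ is near, then $\Delta'\subset B(b_\Delta;r)\subset U$, and we call $\Delta$ \emph{bad} when $\partial\Delta'$ meets the tube around $b_\Delta+L_\Delta$.

Let us project on $L_\Delta^\perp\simeq\R^k$, with $b_\Delta$ as origin, and divide by $t$. If $\Delta$ is bad, then $k$ of its projected vertices have a convex combination of norm at most $4\eta$, so their determinant is $O(\eta)$. These points are independent, with bounded densities supported in a bounded set. The probability $q$ that $\Delta$ is bad therefore tends to $0$ with $\eta$, uniformly in $\Delta$. Each of these events is independent of the family of all the others except at most $N=N(n)$. For $\eta$ small we have $\e\,q(N+1)\le1$, and the Lov\'asz local lemma \cite[Chapter 5]{AS} provides a choice of the vertices for which no simplex is bad.

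Suppose that $Z$ is linked at none of the $(b_\Delta,r)$. The complement of the tube in $B(b_\Delta;r)$ is homotopy equivalent to $\Sigma(b_\Delta,r,L_\Delta)$. The cycle $\partial\Delta'$ is thus homologous there to a multiple of this sphere, and it bounds a chain $c_\Delta$ in $B(b_\Delta;r)\setminus Z$. The cycle $\Delta'-c_\Delta$ bounds in the ball. Replacing every near simplex $\Delta'$ by $c_\Delta$, we represent our nonzero class by a chain in $U\setminus Z$, which is a contradiction.
\end{proof}

\subsection{From linking to flatness}

\begin{proposition}\label{prop:pinched}
Let $R_j\to\infty$, let $u_j$ be minimizers on $B(0;R_j)$, and let $Z_j\ni0$ be relatively closed subsets of $B(0;R_j)$. Assume that, for some $\theta_0\in(0,\infty)$,
\[
 \theta_{u_j}(0,R_j)\to\theta_0,\qquad\liminf_{j\to\infty}\ \inf_{Z_j}\Theta_{u_j}\ge\theta_0 .
\]
\begin{enumerate}[(i)]
\item For large $j$, the set $Z_j$ is thin at $(b,r)$ for all $b\in Z_j\cap B(0;1)$ and $r\le1$.
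\item If moreover each $Z_j$ is linked at $(0,1)$, then for every $\delta\in(0,1)$ and all large $j$ the pair $(u_j,Z_j)$ is $\delta$-flat in $B(0;\delta/8)$ with respect to the cylinders of density $\theta_0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of proposition \ref{prop:pinched}]
Let $b_j\in Z_j\cap B(0;1)$ and $r_j\le1$ be arbitrary. For fixed $R$ and large $j$, monotonicity gives
\[
 \Theta_{u_j}(b_j)\le\theta_{u_j}(b_j,Rr_j)\le\theta_{u_j}(b_j,R_j-1)\le\Bigl(\frac{R_j}{R_j-1}\Bigr)^{n-p}\theta_{u_j}(0,R_j).
\]
By proposition \ref{prop:classical}, a subsequence of $(u_j)_{b_j,r_j}$ converges to a homogeneous minimizer $\varphi$ of density $\theta_0$. We can also assume that $(Z_j)_{b_j,r_j}$ converges locally in the Hausdorff sense to a closed set $Z_\infty$. The points of $Z_\infty$ have density at least $\theta_0$. They thus belong to the spine $P$ of $\varphi$, whose dimension is at most $m$. Since $(b_j,r_j)$ was arbitrary, (i) follows.

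Under the assumption of (ii), let $b_j\in B(0;\delta/8)$ and $r_j\le\delta/8$. Any $m$-plane $L\supset P$ is admissible at $(b_j,4r_j/\delta)$ for large $j$. By lemma \ref{lem:persist}, the projection of $Z_\infty$ on $L$ contains $L\cap B(0;2/\delta)$. Hence $P=L$, the map $\varphi$ is a cylinder, and $Z_\infty$ coincides with its spine in $B(0;2/\delta)$. The conditions of definition \ref{def:flat} therefore hold at $(b_j,r_j)$ for large $j$.
\end{proof}

\subsection{Proofs of theorems \ref{thm:structure} and \ref{thm:criterion}}

We use two facts from dimension theory \cite[Chapters III and VII]{HW}. The topological dimension does not exceed the Hausdorff dimension. A countable union of compact sets of dimension at most $m-1$ has dimension at most $m-1$.

\begin{proof}[Proof of theorem \ref{thm:structure}]
The set $\Gamma_u$ is open in $\Sing u$ by definition. If the conclusion fails, there is a compact set $K\subset\Sing u\setminus\Gamma_u$ of dimension $m$. Let $K'$ be the compact set of those points of $K$ all of whose neighborhoods in $K$ have dimension $m$. The set $K\setminus K'$ is a countable union of compact sets of dimension at most $m-1$. Hence $K'\ne\varnothing$, and every closed neighborhood in $K'$ of a point of $K'$ has dimension $m$.

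The function $\Theta_u$ is upper semicontinuous. By Baire's theorem, its restriction to $K'$ is continuous at some point $a$. Let $\theta_0\doteq\Theta_u(a)>0$. Consider any sequences $b_j\in K'$ with $b_j\to a$ and $r_j\to0$, and choose $R_j\to\infty$ with $R_jr_j\to0$. By monotonicity and by continuity at $a$, the maps $u_{b_j,r_j}$ and any closed subsets of $K'_{b_j,r_j}\cap B(0;R_j)$ containing $0$ satisfy the assumptions of proposition \ref{prop:pinched}. By assertion (i) of that proposition, $K'$ is thin at $(b,r)$ whenever $b\in K'$ is close to $a$ and $r$ is small.

For large $j$, lemma \ref{lem:dimension} thus applies to $K_j\doteq K'\cap\bar B(a;1/j)$. It gives $b_j\in K_j$ and $r_j\le1/j$ such that $K_j$ is linked at $(b_j,r_j)$. By proposition \ref{prop:pinched}(ii) and proposition \ref{prop:epsreg}, $b_j\in\Gamma_u$ for large $j$. This contradicts $b_j\in K$.
\end{proof}

Theorem \ref{thm:criterion} follows by applying the next proposition to rescalings of $u$ at $a$.

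\begin{proposition}\label{prop:topological}
Let $\N$ be analytic. Let $u_j$ be minimizers converging in $W^{1,p}_\loc(\R^n)$ to a cylinder $\varphi$ whose link is not homotopic to a constant. Assume that, for every $R$,
\[
 \liminf_{j\to\infty}\ \inf\{\Theta_{u_j}(b):b\in\Top u_j\cap B(0;R)\}\ge\Theta_\varphi(0).
\]
Then there is $c>0$ such that $\Sing u_j\cap B(0;c)\subset\Gamma_{u_j}$ for all large $j$.
\end{proposition}

\begin{proof}[Proof of proposition \ref{prop:topological}]
Let $Z_j$ be the closure of $\Top u_j$. By upper semicontinuity, the assumed lower bound on the density extends to $Z_j$. Locally, $\Sing u_j$ lies in arbitrarily small neighborhoods of the spine $L$ of $\varphi$ as $j\to\infty$. Fix $t\in(0,1]$ and let $\Sigma\doteq\Sigma(0,t,L)$. For large $j$, the map $u_j|_\Sigma$ is continuous and homotopic to the link.

We claim that $\Sigma$ is not homotopic to a constant in $B(0;2)\setminus Z_j$. Otherwise it would bound a smooth map $g$ from the closed $k$-disk into this open set. The set $\Sing u_j\setminus Z_j$ has Hausdorff dimension at most $m-1$. The set of differences $X-g(z)$, with $X\in\Sing u_j\setminus Z_j$, thus has Hausdorff dimension at most $n-1$. Hence some arbitrarily small translate of $g$ avoids $\Sing u_j$. Composing it with $u_j$, we would contract the link.

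Since $t$ is arbitrary, there are points $a_j\in Z_j$ with $a_j\to0$. By the claim with $t=1$, the set $Z_j$ is linked at $(a_j,1)$ for large $j$. If $R_j\to\infty$ slowly enough, proposition \ref{prop:pinched}(ii) applies to $u_j(a_j+\cdot)$ and $Z_j-a_j$, with $\theta_0=\Theta_\varphi(0)$. We conclude by proposition \ref{prop:epsreg}.
\end{proof}

\section{Line defects when $p<2$}\label{sec:lines}

In this section $k=2$. If $\gamma$ is a closed geodesic of length $\ell(\gamma)$, then
\begin{equation}\label{eq:vortex}
 \int_{|x|<\rho}\frac{|D(\gamma(x/|x|))|^p}{p}=\frac{\ell(\gamma)^p\rho^{2-p}}{(2\pi)^{p-1}p(2-p)} .
\end{equation}
We recall some notions from \cite{MRV,VV}. The least length in the free homotopy class of a loop $\gamma$ is denoted by $\lambda(\gamma)$. Loops $\gamma_1,\dots,\gamma_q$ \emph{resolve} $\gamma$ if $\gamma$ extends continuously to a disk with $q$ holes, with the values $\gamma_i$ around the holes. The \emph{singular energy} $\Esg(\gamma)$ is the infimum of $\sum_i\lambda(\gamma_i)^2/4\pi$ over all resolutions. The class of $\gamma$ is \emph{atomic} if $\Esg(\gamma)=\lambda(\gamma)^2/4\pi$.

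\begin{lemma}\label{lem:atomic}
There are $p_0<2$ and $\ell_0$, depending only on $\N$, such that for $p\in(p_0,2)$ the link $\gamma$ of every cylinder has length at most $\ell_0$ and lies in a nontrivial atomic class. If $\N$ is analytic, then $p_0$ can be chosen so that moreover $\ell(\gamma)=\lambda(\gamma)$.
\end{lemma}

\begin{proof}[Proof of lemma \ref{lem:atomic}]
Let $p\ge3/2$ and $\ell\doteq\ell(\gamma)$. By the extension theorem of \textsc{Hardt} and \textsc{Lin} \cite{HL87}, in the form of \cite[Proposition 1.1]{VV}, the loop $\gamma$ has an extension $v$ to the unit disk with
\[
 (2-p)\int|Dv|^p\le C\iint_{\Sph^1\times\Sph^1}\frac{d_\N(\gamma(x),\gamma(x'))^p}{|x-x'|^p}\le C\int_0^\infty\min\Bigl(\ell,\frac1t\Bigr)^p\dd t\le C\ell^{p-1},
\]
where the constants do not depend on $p$. Since $\gamma(x/|x|)$ is a minimizer on $\R^2$, \eqref{eq:vortex} gives $\ell\le\ell_0$.

Consider now links $\gamma_j$ corresponding to exponents $p_j\nearrow2$. A subsequence converges smoothly to a closed geodesic $\gamma$, which is nonconstant because the injectivity radius of $\N$ is positive. For large $j$, the loop $\gamma_j$ is homotopic to $\gamma$. Given a resolution of $\gamma$ by shortest geodesics, we extend $\gamma_j$ to the perforated disk with a uniform Lipschitz bound, and homogeneously in the holes. Comparing energies with \eqref{eq:vortex}, multiplying by $2-p_j$ and letting $j\to\infty$, we find
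\[
 \frac{\ell(\gamma)^2}{4\pi}\le\Esg(\gamma)\le\frac{\lambda(\gamma)^2}{4\pi}\le\frac{\ell(\gamma)^2}{4\pi}.
\]
Thus $\gamma$ is a shortest loop in a nontrivial atomic class. If $\N$ is analytic, the inequality \eqref{eq:LS} for the Dirichlet energy of loops gives $\ell(\gamma_j)=\ell(\gamma)$ for large $j$. The lemma follows by contradiction.
\end{proof}

The next lemma holds for every $p\in(1,2)$; compare \cite{HL95} for the circle.

\begin{lemma}\label{lem:prime}
The link of a cylinder is not a multiple cover of a closed geodesic.
\end{lemma}

\begin{proof}[Proof of lemma \ref{lem:prime}]
Identify $\R^2$ with $\mathbb C$, and assume that the link is $\gamma(\omega^q)$ with $q\ge2$. Let $\chi$ be a cutoff function supported in the unit disk and equal to $1$ for $|z|\le1/2$. Set $F_\varepsilon(z)\doteq z^q-\varepsilon\chi(z)$ and $v_\varepsilon\doteq\gamma(F_\varepsilon/|F_\varepsilon|)$. On $\{|z|>1/2\}$, the energies of $v_\varepsilon$ and $v_0$ differ by $O(\varepsilon)$.

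On $\{|z|<1/2\}$ we have $|Dv_\varepsilon|=|\gamma'|\,|F_\varepsilon'|/|F_\varepsilon|$. We use the variable $w=z^q/\varepsilon$ and set $\beta\doteq(2-p)(1-1/q)>0$. The difference of the energies there is a fixed positive multiple of
\[
 \varepsilon^{(2-p)/q}\int_{|w|<2^{-q}/\varepsilon}|w|^{-\beta}\bigl(|w-1|^{-p}-|w|^{-p}\bigr)\dd w .
\]
The integral of $|w-1|^{-p}-|w|^{-p}$ over any disk centered at $0$ is negative. We write the truncated weight $|w|^{-\beta}$ as a positive superposition of characteristic functions of such disks. Keeping only the radii between $1$ and $2$, we see that the displayed integral is at most $-c<0$ for small $\varepsilon$. Since $(2-p)/q<1$, the map $v_\varepsilon$ has less energy than $v_0$ for small $\varepsilon$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:lines}]
Let $p>p_0$. Only finitely many free homotopy classes contain a loop of length at most $\ell_0$. By lemma \ref{lem:atomic}, $\Theta_u$ thus takes finitely many values on $\Top u$, and no link is contractible. In every open set that meets $\Top u$, a point of $\Top u$ of least density satisfies the assumptions of theorem \ref{thm:criterion}. This proves (i).

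Under the assumptions of (ii), every link is non-contractible and has length $\Sys(\N)$. For the circle and the projective spaces this follows from lemma \ref{lem:prime}, and in the other case from lemma \ref{lem:atomic}. Hence all cylinders have the same density, and $\Top u\subset\Gamma_u$ by theorem \ref{thm:criterion}. The reverse inclusion holds by definition. The bound on the Hausdorff dimension is proposition \ref{prop:classical}(iv).

Let finally $n=3$, and suppose that distinct points $b_j\in\Sing u\setminus\Gamma_u$ converge to $a\in\Omega$. Set $r_j\doteq|b_j-a|$. Along a subsequence, $u_{a,r_j}$ converges to a homogeneous minimizer $v$, and $(b_j-a)/r_j$ converges to a point $b\in\Sing v$ with $|b|=1$. A tangent map $\varphi$ of $v$ at $b$ is nonconstant and invariant in the direction $b$, so it is a cylinder. By a diagonal argument, there are radii $t_j$ such that $u_{b_j,t_j}\to\varphi$. Proposition \ref{prop:topological} then gives $b_j\in\Gamma_u$ for large $j$, a contradiction.
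\end{proof}

\section{The case of non-analytic manifolds}\label{sec:smooth}

For a smooth target, the links may drift forever \cite{White}. The defect is nevertheless regular when its link minimizes the energy.

\begin{theorem}\label{thm:smooth}
Let $1<p\le2$, let $\N$ be a smooth compact Riemannian manifold and let $u:\Omega\to\N$ be a minimizer. Assume that \eqref{eq:lsc} holds at $a$, and that some tangent map at $a$ is a cylinder whose link minimizes $\F$ in its free homotopy class. Then, near $a$, the set $\Sing u$ is a $C^{1,\alpha}$ submanifold of dimension $m$.
\end{theorem}

By lemma \ref{lem:atomic}, this applies for every smooth target and $p\in(p_0,2)$ at the points where the link is a shortest non-contractible loop. For $p=2$ it applies, for example, to singularities of degree $\pm1$ of maps into $\Sph^2$ endowed with an arbitrary smooth metric.

\begin{proof}[Proof of theorem \ref{thm:smooth}]
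Let $\varphi_0$ be the link. It is nonconstant and minimizing, so it is not homotopic to a constant. Let $\C$ be the compact set of the cylinders whose links have the same energy as $\varphi_0$ and are homotopic to $\varphi_0$ up to orientation. These links minimize $\F$ in their homotopy classes. Hence $\J\ge0$, and no element of $\C$ has an indicial root in $(-d,0)$.

Apart from the uniqueness of tangent maps, analyticity enters section \ref{sec:flat} only through \eqref{eq:nodrift}. That estimate serves to identify the limits of $w_j^{b_j}(t_j\,\cdot)$ and $w_j^0(t_j\,\cdot)$. If $t_j\to t>0$, both limits are $\varphi$ in any case. If $t_j\to0$, flatness shows that they are two elements $\varphi'$ and $\varphi''$ of $\C$ with spine $\{0\}\times\R^m$. The bound on $\tilde v_j$ gives $|\varphi'-\varphi''|\le|x|^{-\sigma'}\diam\N$, and letting $|x|\to\infty$ we get $\varphi'=\varphi''$. Then $\tilde v$ is a Jacobi field of $\varphi'$, and $-\sigma'\in(-d,0)$ is not an indicial root of $\varphi'$. Hence proposition \ref{prop:decay} holds for this set $\C$, and so does the $C^{1,\alpha}$ regularity of $\delta$-flat defects.

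It remains to check that, in the proof of proposition \ref{prop:topological}, proposition \ref{prop:pinched}(ii) gives flatness with respect to $\C$. Consider $(b_j,r_j)$ as in the proof of proposition \ref{prop:pinched}(ii). By the same argument, the maps $(u_j)_{b_j,r}$ with $r\in[r_j,1/2]$ are uniformly close to cylinders of density $\theta_0$. On the compact set of these cylinders, the homotopy class of the link up to orientation is locally constant. By continuity in $r$, this class is the same at $r=r_j$ as at $r=1/2$, where it is the class of $\varphi_0$. The limit of $(u_j)_{b_j,r_j}$ therefore belongs to $\C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. H. Spencer. \emph{The probabilistic method}. Wiley, fourth edition, 2016.

\bibitem{BVV} B. Bulanyi, J. Van Schaftingen, and B. Van Vaerenbergh. Limiting behavior of minimizing $p$-harmonic maps in 3d as $p$ goes to $2$ with finite fundamental group. arXiv:2401.03583.

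\bibitem{CS} L. Caffarelli and L. Silvestre. An extension problem related to the fractional Laplacian. \emph{Comm. Partial Differential Equations}, 32:1245--1260, 2007.

\bibitem{CLOO} G. Canevari, V. P. C. Le, R. Oliver-Bonafoux, and G. Orlandi. $\Gamma$-convergence of the $p$-Dirichlet energy for manifold-valued maps. arXiv:2505.21257.

\bibitem{GW} R. Gulliver and B. White. The rate of convergence of a harmonic map at a singular point. \emph{Math. Ann.}, 283:539--549, 1989.

\bibitem{HL87} R. Hardt and F.-H. Lin. Mappings minimizing the $L^p$ norm of the gradient. \emph{Comm. Pure Appl. Math.}, 40:555--588, 1987.

\bibitem{HL90} R. Hardt and F.-H. Lin. The singular set of an energy minimizing map from $B^4$ to $S^2$. \emph{Manuscripta Math.}, 69:275--289, 1990.

\bibitem{HL95} R. Hardt and F.-H. Lin. Singularities for $p$-energy minimizing unit vectorfields on planar domains. \emph{Calc. Var. Partial Differential Equations}, 3:311--341, 1995.

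\bibitem{HW} W. Hurewicz and H. Wallman. \emph{Dimension theory}. Princeton University Press, 1941.

\bibitem{JLY} W. Jiang, C. Li, and W. Yu. Prescribed singular sets for stationary harmonic maps. arXiv:2609.21443.

\bibitem{LW} F.-H. Lin and C. Wang. Stable stationary harmonic maps to spheres. \emph{Acta Math. Sin. (Engl. Ser.)}, 22:319--330, 2006.

\bibitem{Luckhaus} S. Luckhaus. Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold. \emph{Indiana Univ. Math. J.}, 37:349--367, 1988.

\bibitem{MRV} A. Monteil, R. Rodiac, and J. Van Schaftingen. Renormalised energies and renormalisable singular harmonic maps into a compact manifold on planar domains. \emph{Math. Ann.}, 383:1061--1125, 2022.

\bibitem{NV} A. Naber and D. Valtorta. Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps. \emph{Ann. of Math.}, 185:131--227, 2017.

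\bibitem{NVV} A. Naber, D. Valtorta, and G. Veronelli. Quantitative regularity for $p$-harmonic maps. \emph{Comm. Anal. Geom.}, 27:111--159, 2019.

\bibitem{SU} R. Schoen and K. Uhlenbeck. A regularity theory for harmonic maps. \emph{J. Differential Geom.}, 17:307--335, 1982.

\bibitem{Simon83} L. Simon. Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. \emph{Ann. of Math.}, 118:525--571, 1983.

\bibitem{Simon93} L. Simon. Cylindrical tangent cones and the singular set of minimal submanifolds. \emph{J. Differential Geom.}, 38:585--652, 1993.

\bibitem{Simon95} L. Simon. Rectifiability of the singular set of energy minimizing maps. \emph{Calc. Var. Partial Differential Equations}, 3:1--65, 1995.

\bibitem{SimonBook} L. Simon. \emph{Theorems on regularity and singularity of energy minimizing maps}. Birkh\"auser, 1996.

\bibitem{Simon97} L. Simon. Schauder estimates by scaling. \emph{Calc. Var. Partial Differential Equations}, 5:391--407, 1997.

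\bibitem{Spanier} E. H. Spanier. \emph{Algebraic topology}. McGraw-Hill, 1966.

\bibitem{Stern} D. Stern. $p$-harmonic maps to $S^1$ and stationary varifolds of codimension 2. arXiv:1802.03053.

\bibitem{VV} J. Van Schaftingen and B. Van Vaerenbergh. Asymptotic behavior of minimizing $p$-harmonic maps when $p\nearrow2$ in dimension 2. \emph{Calc. Var. Partial Differential Equations}, 62, 2023.

\bibitem{Vedovato} M. Vedovato. Quantitative regularity for $p$-minimizing maps through a Reifenberg theorem. \emph{J. Geom. Anal.}, 31:8271--8317, 2021.

\bibitem{White} B. White. Nonunique tangent maps at isolated singularities of harmonic maps. \emph{Bull. Amer. Math. Soc.}, 26:125--129, 1992.

\end{thebibliography}

\end{document}
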